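\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\KK}{\mathrm{K3}}
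\newcommand{\bA}{\mathbb{A}}\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\GG}{\mathbf{G}}\newcommand{\bK}{\mathbf{K}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\can}{\mathrm{can}}

\title{The number of K3 surfaces over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are $q^{20}+O(q^{20-\delta})$ isomorphism classes of K3 surfaces over $\bF_q$, where $\delta>0$ is an absolute constant and the characteristic is arbitrary. Almost all of these surfaces are ordinary, have Picard rank one and have no nontrivial automorphism. Their transcendental Frobenius eigenvalues are distributed like the eigenvalues of a random matrix in $\USp(20)$. For the proof we determine the image of Taelman's functor without assuming semistable reduction.
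\end{abstract}

\maketitle

\section{Introduction}

Let $q=p^e$ be a power of a prime. Polarized K3 surfaces form a $19$-dimensional family in every even degree. Although there are infinitely many families, only finitely many K3 surfaces are defined over $\bF_q$. Lieblich, Maulik and Snowden \cite{LMS} deduced this for $p\geq5$ from the Tate conjecture, which is now a theorem; see \cite{MP,KMP,IIK} and the references there. One may therefore try to list all these surfaces. Kedlaya and Sutherland \cite{KS} listed the quartics over $\bF_2$. Brandhorst and Takada \cite{BT} gave an algorithm which, for fixed $q$, enumerates the lattices with Frobenius that Taelman \cite{Tae} attaches to ordinary K3 surfaces of all degrees. They used it to show that a K3 surface without rational points exists exactly when $q\leq11$; see also \cite{AEKS}.

This raises two questions: how long is the list, and what does a typical entry look like? To our knowledge, not even the order of magnitude of its length was known. Let $\KK(q)$ be the set of $\bF_q$-isomorphism classes of K3 surfaces over $\bF_q$. No polarization is part of the data, and the classes are not weighted.

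\begin{theorem}\label{th:count}
There is an absolute constant $\delta>0$ such that, for all prime powers $q$,
\[ \#\KK(q)=q^{20}+O(q^{20-\delta}). \]
\end{theorem}

The Artin--Tate formula suggests the exponent. It shows that a surface of Picard rank one has degree $O(q)$, and each degree should contribute about $q^{19}$ surfaces. The Lang--Weil estimate does not justify this, since its error term depends on the degree. In fact, the next theorem shows that the surfaces of small degree are negligible. Write $\overline X=X\otimes\Fbar$, and let $P_X(t)$ be the characteristic polynomial of Frobenius on $H^2(\overline X,\bQ_\ell(1))$.

\begin{theorem}\label{th:typical}
For some absolute $\delta>0$, all but $O(q^{20-\delta})$ of the surfaces $X\in\KK(q)$ have the following properties.
\begin{enumerate}
\item $X$ is ordinary, and $\Aut(X)$ is trivial.
\item $P_X(t)=(t^2-1)S(t)$, where $S$ is irreducible of degree $20$.
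\item $\Pic(\overline X)$ has rank $2$, and $\Pic(X)$ is generated by a class of degree greater than $q^\delta$.
\end{enumerate}
\end{theorem}

We also determine the distribution of Frobenius. Let $\mu$ be the distribution of the characteristic polynomial of a Haar-random element of the compact group $\USp(20)$. Let $\Lambda$ be the K3 lattice. We normalize the spinor norm so that the reflection in $v$ has norm $v^2/2$. For $N$ prime to $q$, let $\cC_N\subset\rO(\Lambda/N\Lambda)$ be the image of the set of elements of $\prod_{\ell\mid N}\rO(\Lambda\otimes\bZ_\ell)$ with determinant $-1$ and spinor norm $-q$.

\begin{theorem}\label{th:distribution}
Fix $N\geq1$ and a semialgebraic set $\cA$ of real monic polynomials of degree $20$. Let $q$ be prime to $N$, and let $\cU\subset\cC_N$ be stable under conjugation by $\rO(\Lambda/N\Lambda)$. The number of $X\in\KK(q)$ such that $P_X\in(t^2-1)\cA$ and Frobenius acts on $H^2(\overline X,\mu_N)$ by an element of $\cU$ is
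\[ \mu(\cA)\,\frac{\#\cU}{\#\cC_N}\,q^{20}+O_{\cA,N}(q^{20-\delta}). \]
\end{theorem}

\begin{corollary}\label{cor:statistics}
Choose $X\in\KK(q)$ uniformly at random, and let $q\to\infty$.
\begin{enumerate}
\item The number $(\#X(\bF_q)-q^2-1)/q$ converges in distribution to the trace of a random element of $\USp(20)$.
\item If $q$ stays prime to $N$, the average order of $\Br(X)[N]$ tends to $\sum_{n\mid N}1/n$.
\end{enumerate}
\end{corollary}

The lower bound in Theorem \ref{th:count} requires us to produce K3 surfaces of large degree. Taelman's functor $\Phi$ sends an ordinary K3 surface to a triple $(\Lambda,F,\cK)$, and his description of its image assumes potential semistable reduction. We remove this assumption. We also have to add a positivity condition (Definition \ref{def:positive}), which is missing from the statements in \cite{Tae,BT}. Omitting it would multiply the main term by $10$.

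\begin{theorem}\label{th:Taelman}
For every $q$, the functor $\Phi$ is an equivalence between the groupoid of ordinary K3 surfaces over $\bF_q$ and the groupoid of positive triples.
\end{theorem}

\begin{remark}
Taelman obtained unconditional results for small degree and for large Picard rank. Our proof of Theorem \ref{th:Taelman} follows the strategy of Bragg and Yang \cite{BY}, who combined moduli of twisted sheaves with the density of Hecke orbits. They proved the required good reduction statement when $p\geq5$ and there is a line bundle of degree prime to $p$. We use van Hoften's density theorem \cite{vH} and a change of level at $p$ to remove these restrictions.
\end{remark}

The outline of the count is as follows. An ordinary K3 surface gives an $\rO(\Lambda)$-conjugacy class in a Hecke double coset at $p$, so we count such classes by integrating the kernel of a Hecke operator along the diagonal. This is analogous to Birch's use of the trace formula for elliptic curves \cite{Birch}. The kernel is estimated by decay of matrix coefficients, as in the work of Clozel, Oh and Ullmo \cite{COU}, and the cusp costs only a power of $\log q$. Surfaces of finite height at least $2$ are placed in other double cosets by the liftings of Ito, Ito and Koshikawa \cite{IIK}. Many such surfaces can give the same class, and we bound their number by the degree of a unitary Shimura variety. Supersingular surfaces are bounded with Ogus's Torelli theorem.

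The paper is arranged as follows. We prove Theorem \ref{th:Taelman} in \S\ref{sec:Taelman}. The kernel estimate is established in \S\ref{sec:Hecke} and applied to lattices with Frobenius in \S\ref{sec:lattices}. Non-ordinary surfaces are treated in \S\ref{sec:nonordinary}. The remaining statements above are deduced in \S\ref{sec:proofs}.

The letters $A$, $c$, $\delta$ denote positive absolute constants, which may change from one occurrence to the next. Implied constants are absolute unless stated otherwise. In particular, they do not depend on $p$. We make no attempt to optimize $\delta$.

\section{Taelman's theorem}\label{sec:Taelman}

We fix an isomorphism $\iota\colon\bC_p\to\bC$ and use it to regard $p$-adic varieties as complex varieties. In this section we determine the image of $\Phi$.

\subsection{Positive triples}

Following \cite[\S2]{BT}, let $\cT$ be the groupoid of triples $(\Lambda,F,\cK)$ with the following properties. The lattice $\Lambda$ is even and unimodular of signature $(3,19)$. The map $F$ is an endomorphism of $\Lambda$, and $f=q^{-1}F$ is a semisimple isometry of $\Lambda_\bQ$ whose eigenvalues have absolute value $1$. There is a decomposition
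\begin{equation}\label{eq:slopes}
\Lambda\otimes\bZ_p=\Lambda^0\oplus\Lambda^1\oplus\Lambda^2,\qquad F\Lambda^s=q^s\Lambda^s,
\end{equation}
with summands of ranks $1,20,1$. The largest sublattice $\NS(\Lambda,F)$ on which $f$ has finite order is hyperbolic, and $\cK$ is an $f$-stable Weyl chamber of it. The characteristic polynomial of $f$ is then a product of cyclotomic polynomials and a single irreducible polynomial $S$, by \cite[\S3]{BT}.

The group generated by $-1$ and the Weyl group acts simply transitively on the chambers. An element of this group which carries one $f$-stable chamber to another must therefore commute with $f$. Thus the isomorphism class of a triple depends only on $(\Lambda,F)$. We will use this observation for other hyperbolic lattices with an isometry as well.

\begin{definition}\label{def:positive}
A triple in $\cT$ is \emph{positive} if $\langle\omega,\bar\omega\rangle>0$ for a generator $\omega$ of the line $\Lambda^2\otimes_{\bZ_p,\iota}\bC$.
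\end{definition}

For an ordinary K3 surface $X$ with canonical lift $X_\can$, the triple $\Phi(X)$ consists of $H^2(X_{\can,\bC},\bZ)$, a lift of the Frobenius on $\ell$-adic cohomology, and the ample cone. We use the following results.

\begin{theorem}[{\cite[\S\S2--4]{Tae}}]\label{th:known}
\leavevmode
\begin{enumerate}
\item The functor $\Phi$ is fully faithful. For $\Phi(X)=(\Lambda,F,\cK)$ one has $H^{2,0}=\Lambda^2\otimes_\iota\bC$. The surfaces $\overline X$ and $X_{\can,\bC}$ have the same Picard lattice $\NS(\Lambda,F)$ and the same ample cone.
\item A positive triple defines a projective complex K3 surface with complex multiplication and with $H^{2,0}=\Lambda^2\otimes_\iota\bC$. If this surface has potentially good reduction, then the triple is in the essential image of $\Phi$.
\item A projective lift of an ordinary K3 surface is the canonical lift if and only if its $H^2$ with $\bZ_p$-coefficients is $H^0\oplus H^1(-1)\oplus H^2(-2)$, with unramified $H^i$ of ranks $1,20,1$.
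\end{enumerate}
\end{theorem}

Part (2) is what the proof of \cite[Theorem B]{Tae} gives. Positivity is used there when the surjectivity of the period map is invoked. It is necessary by (1) and the Hodge--Riemann relations.

\subsection{Canonical lifts}

Call a complex K3 surface \emph{canonical} if it is the canonical lift of an ordinary K3 surface over $\Fbar$. We will show that the surface in Theorem \ref{th:known}(2) is canonical.

Let $\cM_{2d}$ be the smooth locus of the moduli stack over $\bZ_{(p)}$ of K3 surfaces with a primitive big and nef class $\xi$ of degree $2d$. It has relative dimension $19$ and contains all points of finite height. Put $L=\xi^\perp\subset\Lambda$. On a finite \'etale cover of $\cM_{2d}$, the Kuga--Satake construction gives a polarized abelian scheme of dimension $2^{21}$ whose moduli map is quasi-finite; see \cite{MP,KMP} and \cite[\S\S4--6]{IIK}. Its complex fibres are the tori $\Cl(\widetilde L_\bR)/\Cl(\widetilde L)$, where $\widetilde L\supset L$ is a lattice of rank $22$ depending only on $d$ and $p$. The complex structure is left multiplication by the product of an orthonormal basis of the period plane. The polarization is $\pm\Tr(xay^*)$ for a fixed element $a$.

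\begin{lemma}\label{lem:isogenous}
Let $Y$ be the complex K3 surface of a positive triple. Then $H^2(Y,\bQ)$ is Hodge isometric to the rational cohomology of a canonical K3 surface.
\end{lemma}

\begin{proof}
Choose a primitive ample class on $Y$, of degree $2d$. Since $L\cong U^2\oplus E_8(-1)^2\oplus\langle-2d\rangle$, the group $\mathrm{GSpin}(L_\bQ)$ is split over $\bQ_p$, even if $p\mid d$. Let $\cS$ be the integral canonical model of its Shimura variety at a sufficiently small level which is hyperspecial at $p$. We do not require this level to stabilize $L$. The representation $\Cl(\widetilde L_\bQ)$ gives an abelian scheme $\mathsf A$ on $\cS$ and a finite map from $\cS$ to a Siegel moduli space.

Let $\Sigma\subset\cS(\bC)$ be the set of points whose rational Hodge structure comes from a positive triple, for some power of $p$. A point $y\in\Sigma$ is a CM point whose Hodge cocharacter is defined over $\iota(\bQ_p)$. By the Shimura--Taniyama formula, $\mathsf A_y$ has potentially good ordinary reduction. Its $p$-adic Galois representation is semisimple, so its Serre--Tate parameters are torsion. Hence, if $y,y'\in\Sigma$ have the same reduction, the identity lifts to a quasi-isogeny $\mathsf A_y\to\mathsf A_{y'}$. This quasi-isogeny respects the subspace $L\otimes\bQ_\ell$ of the endomorphisms of the Tate module, because that subspace is a local system on $\cS$. It therefore induces a Hodge isometry between the two structures on $L_\bQ$.

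The set $\Sigma$ is stable under Hecke operators, and these preserve rational Hodge structures. By \cite[Theorem I]{vH}, the prime-to-$p$ Hecke orbit of an ordinary point is Zariski dense in $\cS_{\Fbar}$. So it suffices to find a nonempty open subset of $\cS_{\Fbar}$ each of whose closed points is the reduction of a point with the rational Hodge structure of a canonical K3 surface.

The stack $\cM_{2d}$ has an ordinary point. For example, the Kummer surface of a product of ordinary elliptic curves contains $U$ in its Picard lattice, and so has primitive nef classes of every positive even degree. Choose a connected scheme $\cB$, \'etale over $\cM_{2d}\otimes W(\Fbar)$, which carries the Kuga--Satake scheme and has nonempty ordinary special fibre. A connected finite \'etale cover of its generic fibre maps to $\cS$, in such a way that $\mathsf A$ pulls back to an abelian scheme isogenous to the Kuga--Satake scheme. Let $\cB'$ be the normalization of $\cB$ in this cover. Good reduction is an isogeny invariant. Thus the map to $\cS$ and the isogeny extend to an open subset $\cB''\subset\cB'$ which meets the special fibre.

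The map $\cB''_{\Fbar}\to\cS_{\Fbar}$ contracts no curve. Indeed, along such a curve the Kuga--Satake variety would be isogenous to a constant ordinary abelian variety. The latter has only finitely many subgroup schemes of each order, so the family would be isotrivial, contrary to quasi-finiteness. Both sides have dimension $19$, so the image contains a nonempty open set.

Finally let $z\in\cB''(\Fbar)$. The canonical lift of the corresponding K3 surface is a section of $\cB$. By going down for $\cB'\to\cB$, it lifts to a point of characteristic zero which specializes to $z$. The image of that point in $\cS$ is as required.
\end{proof}

The next proof uses Huybrechts's description of isogenies by twisted sheaves \cite{Huy}.

\begin{lemma}\label{lem:neighbor}
Let $\Lambda$ be the lattice of a canonical K3 surface. Let $\Lambda'\subset\Lambda_\bQ$ be an even unimodular lattice such that $\Lambda'\otimes\bZ_p$ contains $\Lambda^0\oplus\Lambda^2$. Then the K3 surface with Hodge structure $\Lambda'$ is canonical.
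\end{lemma}

\begin{proof}
Apply the Cartan decomposition at each prime, and at $p$ apply it to $\rO(\Lambda^1)$. This connects $\Lambda$ to $\Lambda'$ by a chain of Kneser neighbors. We may therefore assume that
\[ \Lambda'=\{x\in\Lambda\mid\langle x,b\rangle\equiv0\bmod\ell\}+\bZ\,b/\ell, \]
where $\ell$ is prime, $b\in\Lambda\setminus\ell\Lambda$ and $2\ell^2\mid b^2$, and where $b\bmod p$ lies in $\Lambda^1/p\Lambda^1$ if $\ell=p$.

Let $\cX$ be the given canonical lift and $X$ its special fibre. We extend the base ring freely. The class $b\bmod\ell$ extends to $H^2_{\mathrm{fl}}(\cX,\mu_\ell)$. For $\ell\neq p$ this is smooth proper base change. For $\ell=p$ it follows from \cite[\S2]{Tae}: the group $\Lambda^1/p\Lambda^1$ is the $p$-torsion of the \'etale summand of the enlarged formal Brauer group, and it restricts isomorphically onto $H^2_{\mathrm{fl}}(X,\mu_p)$. Let $\alpha\in\Br(\cX)$ be the resulting Brauer class. The two geometric fibres have the same Picard group, so either $\alpha$ is trivial or it has order $\ell$ on both.

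In the Mukai lattice twisted by the B-field $b/\ell$, the vector $v=(\ell,b,b^2/2\ell)$ is primitive, isotropic and algebraic. The map $(r,x,s)\mapsto x-rb/\ell$ is a Hodge isometry $v^\perp/v\to\Lambda'$. Choose a polarization generic for $v$. By \cite[Theorem 3.19]{Yos}, the moduli space $M(v)$ of stable twisted sheaves on $\cX_\bC$ is a K3 surface with lattice $v^\perp/v$.

Semistable twisted sheaves with vector $v$ are stable on $X$ as well. If $\alpha$ has order $\ell$, this holds because the rank of every twisted sheaf is divisible by $\ell$. If $\alpha$ is trivial, it is the usual statement for a primitive vector and a generic polarization \cite[\S4.C]{HL}, \cite{Lan04}. Represent $\alpha$ by an Azumaya algebra. Its semistable modules have a projective moduli scheme over the base, by the construction in \cite[\S1]{Lan14}. Let $\cX'$ be the closure of $M(v)$ in this scheme. The special fibre of $\cX'$ has pure dimension $2$. Its tangent spaces embed in groups $\mathrm{Ext}^1$ of dimension $v^2+2=2$. Hence $\cX'$ is smooth.

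The special fibre of $\cX'$ has trivial canonical bundle and $b_2=22$, so it is a K3 surface. The isometry $H^2(\cX'_\bC,\bQ)\cong\Lambda_\bQ$ is induced by an algebraic cycle, so it is Galois equivariant after a finite extension. By the crystalline comparison theorem the special fibre is ordinary. By Theorem \ref{th:known}(3), $\cX'$ is its canonical lift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Taelman}]
Let $(\Lambda',F,\cK)$ be a positive triple with complex surface $Y$. By Lemma \ref{lem:isogenous}, we may identify $\Lambda'_\bQ$ with $\Lambda_\bQ$, where $\Lambda$ is the lattice of $X_\can$ for some ordinary $X$ over $\Fbar$. The decompositions \eqref{eq:slopes} agree rationally, since they are determined by the Hodge structure and $\iota$. Thus $\Lambda'^2=p^j\Lambda^2$ and $\Lambda'^0=p^{-j}\Lambda^0$ for some $j$.

The CM field $E$ of $Y$ is embedded in $\bQ_p$ by its action on $\Lambda^2$. Replacing $X$ by its Frobenius twist conjugates $X_\can$ by a Frobenius element at this place of $E$. By the main theorem of complex multiplication for K3 surfaces \cite{Riz,Val}, this replaces $\Lambda$ by $(s/\bar s)^{\pm1}\Lambda$. Here $s$ is an id\`ele which is a uniformizer at this place and $1$ elsewhere, and it acts trivially on the N\'eron--Severi part. So the twist multiplies $\Lambda^2$ by $p^{\pm1}$, and we can arrange that $j=0$. Lemma \ref{lem:neighbor} now shows that $Y$ is canonical, and Theorem \ref{th:known} finishes the proof.
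\end{proof}

\begin{remark}
Since $S$ is irreducible, every triple in $\cT$ is positive for a suitable $\iota$. Hence $1+\Tr F+q^2$ is always the number of points of a K3 surface, and is never negative. This answers the question in the introduction of \cite{Tae}. The non-existence theorem of \cite{BT} uses only the existence of $\Phi$, so it is not affected by the positivity condition.
\end{remark}

\section{Hecke operators}\label{sec:Hecke}

From now on we fix a K3 lattice $\Lambda$, and put $V=\Lambda_\bQ$, $G=\rO(V_\bR)$ and $\Gamma=\rO(\Lambda)$. In this section we estimate the kernel of a Hecke operator on $\Gamma\backslash G$, uniformly in the cusp.

Let $D$ be the symmetric space of positive $3$-planes in $V_\bR$, with base point $x_0$. We have $\dim G=231$ and $\dim D=57$. For $x\in D$, changing the sign of the form on $x^\perp$ gives a Euclidean norm $|\cdot|_x$ with $|\langle u,v\rangle|\leq|u|_x|v|_x$. Put
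\[ \hgt(x)=\max_{0\neq v\in\Lambda}|v|_x^{-1},\qquad \hgt(g)=\hgt(gx_0). \]
Let $B_r\subset G$ be the set of elements of operator norm at most $r$ for $|\cdot|_{x_0}$. It is compact, semialgebraic and stable under inversion. Normalize Haar measure by $\vol(\Gamma\backslash G)=1$, and let $Y_H\subset\Gamma\backslash G$ be the set where $\hgt\leq H$.

The group $G$ has rational and real rank $3$. By reduction theory, for $H\geq2$ the complement of $Y_H$ has volume $O(H^{-c})$, and $Y_H$ is covered by $O((\log H)^3)$ sets $\Gamma gB_2$. Put
\[ \rho(g)=\#(\Gamma\cap gB_{25}g^{-1}). \]
If $g'\in gB_2$, then at least $\rho(g')$ translates $\gamma g'$ lie in $gB_{50}$. The integral of $\rho$ over $\Gamma\backslash\Gamma gB_2$ is therefore at most $\vol(B_{50})$, and so
\begin{equation}\label{eq:cusp}
\int_{Y_H}\rho(g)\,dg\ll(\log H)^3.
\end{equation}

Let $\GG=\rO(V)$ as an algebraic group. Let $\bK=\rO(\Lambda\otimes\widehat\bZ)$, with volume $1$, and let $\bK(N)$ be its principal congruence subgroup of level $N$. The lattice $\Lambda$ is unique in its genus and $\Gamma$ meets every component of $G$. Hence $\GG(\bA)=\GG(\bQ)G^\circ\bK$.

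For integers $\lambda=(\lambda_1\geq\dots\geq\lambda_{11}\geq0)$, let $a_\lambda\in\GG(\bQ_p)$ act by $p^{\pm\lambda_i}$ on a hyperbolic basis of $\Lambda\otimes\bZ_p$. Put $\cH_\lambda=\GG(\bQ)\cap\bK a_\lambda\bK$. The number of lattices $f\Lambda$ with $f\in\cH_\lambda$ is
\begin{equation}\label{eq:degree}
\deg_\lambda=\vol(\bK a_\lambda\bK)\ll p^{\sum_i(22-2i)\lambda_i}.
\end{equation}

Let $\mathfrak X$ be the group of characters of $\GG(\bA)$ which are trivial on $\GG(\bQ)$ and on the image of $\Spin(V)(\bA)$. They take the values $\pm1$, and each is determined by its restriction to $\bK$. Let $L^2_0$ be their orthogonal complement in $L^2(\GG(\bQ)\backslash\GG(\bA))$. By strong approximation, $L^2_0$ has no nonzero vector fixed by $\Spin(V)(\bQ_p)$. We apply Oh's bound \cite[Theorem 1.1]{Oh} with the highest root. It bounds matrix coefficients at $a_\lambda$ by $(n+1)p^{-n/2}$, where $n=\lambda_1+\lambda_2$, times the square roots of the dimensions of the spans of the two vectors under the maximal compact subgroup. Hence, for $\bK(N)$-invariant $u,u'\in L^2_0$ and $a\in\bK a_\lambda\bK$,
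\begin{equation}\label{eq:Oh}
|(u,au')|\ll N^Ap^{-\lambda_1/3}\|u\|\,\|u'\|.
\end{equation}

Let $\tau\colon\bK a_\lambda\bK\to[0,1]$ be bi-invariant under $\bK(N)$, and let $\Omega\subset B_4$ be semialgebraic. Define
\[ k_{\tau,\Omega}(g)=\sum_{f\in\cH_\lambda}\tau(f)\,1_\Omega(g^{-1}fg),\qquad
M(\tau,\Omega)=\sum_{\chi\in\mathfrak X}\int\tau\chi\cdot\int_\Omega\chi. \]
The second sum has at most $N^A$ nonzero terms. For $\tau=1$ it equals $\deg_\lambda\vol(\Omega)$.

\begin{proposition}\label{prop:kernel}
For all $g\in G$ we have
\[ k_{\tau,\Omega}(g)=M(\tau,\Omega)+O\bigl(N^A\deg_\lambda\,p^{-c\lambda_1}\rho(g)\bigr). \]
The implied constant depends only on the complexity of the semialgebraic set $\Omega$.
\end{proposition}

\begin{proof}
Let $U_\varepsilon$ be a small symmetric ball of radius $\varepsilon$ about $1\in G^\circ$, and put $\psi=1_{U_\varepsilon}/\vol(U_\varepsilon)$. Put $\Omega^+=\Omega U_\varepsilon$ and $\Omega^-=\{b\mid bU_\varepsilon\subset\Omega\}$. Then
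\[ 1_{\Omega^-}*\psi\leq1_\Omega\leq1_{\Omega^+}*\psi. \]
The boundary of $\Omega$ has bounded complexity and positive codimension, so $\vol(\Omega^+\setminus\Omega^-)\ll\varepsilon$; see \cite[Chapter 5]{YC}.

For a bounded function $\varphi\geq0$ supported in $B_5$, define a function on $\GG(\bQ)\backslash\GG(\bA)$ by
\[ P_\varphi(y)=[\bK:\bK(N)]\sum_{f\in\GG(\bQ)}\varphi(g^{-1}fy_\infty)\,1_{\bK(N)}(fy_{\mathrm{fin}}). \]
If $f$ and $f'$ both contribute, then $f'f^{-1}\in\Gamma\cap gB_{25}g^{-1}$. Therefore
\[ \|P_\varphi\|_2^2\leq\|P_\varphi\|_\infty\|P_\varphi\|_1\leq N^A\rho(g)\|\varphi\|_\infty\|\varphi\|_1. \]
Unfolding gives
\[ \sum_f\tau(f)\,(\varphi*\psi)(g^{-1}fg)=\int\tau(a)\,(P_\varphi,aP_\psi)\,da. \]
Take $\varphi=1_{\Omega^\pm}$. On the right, the projections to the span of $\mathfrak X$ contribute
\[ M(\tau,\Omega^\pm)=M(\tau,\Omega)+O(N^A\deg_\lambda\varepsilon). \]
By \eqref{eq:Oh}, the projections to $L^2_0$ contribute $O(N^A\deg_\lambda p^{-\lambda_1/3}\varepsilon^{-116}\rho(g))$. Since $\rho\geq1$, the result follows on taking $\varepsilon$ to be a small multiple of $p^{-\lambda_1/400}$.
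\end{proof}

\section{Counting Frobenius lattices}\label{sec:lattices}

In this section we count $\Gamma$-conjugacy classes $[f]$ in $\cH_\lambda$. We assume that $\lambda_1\leq e$, so that $F=qf$ preserves $\Lambda$. We write $\Gamma_f$ for the centralizer of $f$ in $\Gamma$ and $D_f$ for its fixed locus in $D$. We take $H=q^A$ with $A$ sufficiently large. Note that finite subgroups of $\Gamma$ have bounded order.

\subsection{Upper bounds}

\begin{definition}
An element $f\in\rO(V)$ is \emph{regular} if $D_f\neq\emptyset$ and its eigenvalues are distinct. We use the same term for elements of $G$. We say that $f\in\rO(V)$ is \emph{of K3 type} if it is semisimple and there is an $f$-stable orthogonal decomposition $V=V_1\oplus V_-\oplus V_T$ with the following properties.
\begin{enumerate}
\item $V_1=\ker(f-1)$ has signature $(1,r-1)$ for some $r\geq1$.
\item $V_-$ is negative definite, and $f$ has finite order on it.
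\item The characteristic polynomial on $V_T$ is $S^m$, where $S$ is irreducible, is not cyclotomic, and has all its roots on the unit circle.
\end{enumerate}
\end{definition}

If $f$ is regular, then $D_f$ is a single point $x_f$ and $\Gamma_f$ is finite. We put $w(f)=1$.

If $f$ is of K3 type, then $V_T$ is a hermitian space of rank $m$ over the CM field $E=\bQ[t]/(S)$. It has signature $(1,m-1)$ at one real place of the totally real subfield $E_0$, and it is negative definite at the others. Hence $D_f=D_1\times\bB_f$, where $D_1$ is a real hyperbolic space of dimension $r-1$ and $\bB_f$ is a complex ball of dimension $m-1$. Let $\Gamma_f'\subset\Gamma_f$ be the subgroup acting trivially on $V_T^\perp$. We put
\[ w(f)=\vol(\Gamma_f'\backslash\bB_f), \]
which is finite, and equals $1$ if $m=1$.

\begin{lemma}\label{lem:mass}
Let $f\in\cH_\lambda$ be regular or of K3 type. Then
\[ \vol\bigl(\Gamma_f\backslash\{g\in G\mid g^{-1}fg\in B_4,\ \hgt(g)\leq H\}\bigr)\gg w(f). \]
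If $f$ is regular, then $\hgt(x_f)\leq H/2$.
\end{lemma}

\begin{proof}
Let $D_f'\subset D_f$ be the part of height at most $H/2$. If $gx_0\in D_f'$, then all of $gB_2$ lies in the set under consideration. This set therefore contains the preimage of a normal tube of fixed radius about $D_f'$. Since $D$ has nonpositive curvature and $D_f$ is totally geodesic, it suffices to show that $\vol(\Gamma_f\backslash D_f')\gg w(f)$.

Put $s_0=q^{-11}$. Suppose that $u,u'\in\Lambda$ have norm at most $s_0$ at a point of $D_f$. The integers $\langle F^iu,u'\rangle$, for $0\leq i\leq21$, have absolute value less than $1$. Hence
\begin{equation}\label{eq:orthogonal}
\bQ[f]u\perp\bQ[f]u'.
\end{equation}
If $f$ is regular, every $f$-stable subspace of $V$ is nondegenerate. Taking $u=u'$ gives $\hgt(x_f)\leq q^{11}$, which settles this case.

Now let $f$ be of K3 type. For an isotropic line in $V_1$ and $s>0$, consider the set of points of $D_1$ at which some nonzero lattice vector in the line has norm at most $s$. This is a horoball, and we say that it has level $s$. Isotropic $E$-lines in $V_T$ give horoballs in $\bB_f$ in the same way. Both spaces have Witt index at most $1$. So, by \eqref{eq:orthogonal}, the horoballs of level $s_0$ in each factor are disjoint. Let $D_1'$ and $\bB_f'$ be the complements of the horoballs of level $s_0/2$.

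We claim that $D_1'\times\bB_f'\subset D_f'$. The projections to $V_1,V_-,V_T$ are polynomials in $F$. Their denominators divide resultants of factors of the minimal polynomial of $F$, so they have a common denominator $n\leq q^{O(1)}$. We may assume that $H\geq4n/s_0$. At a point of $D_f$ of height greater than $H/2$, projecting a shortest vector and multiplying by $n$ gives a nonzero lattice vector $u$ in one of the three summands, of norm at most $s_0/2$. By \eqref{eq:orthogonal}, $\bQ[f]u$ is isotropic. Thus $u\notin V_-$, and the point lies over one of the removed horoballs. This proves the claim.

In a finite-volume quotient of a rank-one symmetric space of dimension at least $2$, halving the level of an embedded cusp divides its volume by at least $2$. Hence $\vol(\Gamma_f'\backslash\bB_f')\geq w(f)/2$.

We also have $\vol(\rO(\Lambda\cap V_1)\backslash D_1')\gg1$. For $r\geq3$ this follows from the same fact and the Kazhdan--Margulis lower bound for covolumes. For $r=2$ and $V_1$ anisotropic, it follows from the lower bound for regulators of real quadratic fields. For $r=2$ and $V_1$ isotropic, the group is finite and $D_1'$ is a segment of length $\gg1$. For $r=1$ there is nothing to prove.

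The kernel of $\Gamma_f\to\rO(\Lambda\cap V_1)$ contains $\Gamma_f'$ with bounded index, because $V_-$ is definite. Multiplying the two volume bounds gives the lemma.
\end{proof}

For $g\in G$, let $\Psi(g)$ be the product of the discriminant of its characteristic polynomial, the numbers $\det\Phi_n(g)$ for all cyclotomic polynomials $\Phi_n$ with $n\geq3$ and degree at most $22$, and the numbers $\Tr g-j$ for integers $|j|\leq22$. This polynomial does not vanish identically on any component of $G$.

\begin{proposition}\label{prop:upper}
Let $[f]$ run over the classes in $\cH_\lambda$ which are regular or of K3 type. Then
\[ \sum_{[f]}w(f)\ll\deg_\lambda(\log q)^3,\qquad
\sum_{\Psi(f)=0}w(f)\ll\deg_\lambda\,p^{-c\lambda_1}(\log q)^3. \]
\end{proposition}

\begin{proof}
Take $\Omega=B_4$ for the first sum, and $\Omega=B_4\cap\{\Psi=0\}$, which has volume $0$, for the second. By unfolding and Lemma \ref{lem:mass}, each sum is $\ll\int_{Y_H}k_{1,\Omega}$. Now apply Proposition \ref{prop:kernel} and \eqref{eq:cusp}.
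\end{proof}

\subsection{The generic classes}

We now take $\lambda=(e,0,\dots,0)$ and write $\cH=\cH_\lambda$. Two even unimodular lattices $M,M'\subset V$ are \emph{$p^j$-neighbors} if $M/(M\cap M')$ is cyclic of order $p^j$. The image of $p^jM'$ in $M/pM$ is then an isotropic line, which we call the \emph{direction} of $M'$ from $M$. The $p^j$-neighbors of $M$ correspond bijectively to the isotropic lines in $M/p^jM$; see \cite[Chapter 3]{CL}. Let $\nu=p^{20}+O(p^{19})$ be the number of isotropic lines in $\Lambda/p\Lambda$. Exactly $p^{20}$ of them are not orthogonal to a given one. An isometry $f$ lies in $\cH$ if and only if $f\Lambda$ is a $q$-neighbor of $\Lambda$. Hence
\[ \deg_\lambda=(q/p)^{20}\nu. \]

For $f\in\cH$, the map $F\bmod p$ has rank one. Its image is the direction of $f\Lambda$, and its kernel is the orthogonal complement of the direction of $f^{-1}\Lambda$. We call $f$ \emph{ordinary} if these two directions are not orthogonal, or equivalently if $p\nmid\Tr F$. This is also equivalent to \eqref{eq:slopes}. Indeed, if $f$ is ordinary, Hensel's lemma gives lines $\Lambda^0$ and $\Lambda^2$ on which $qf$ and $qf^{-1}$ act by units. They span a unimodular plane, and the elementary divisors of $f$ force it to preserve the orthogonal complement $\Lambda^1$. The converse is clear.

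Let $C$ be the component of $G$ containing the reflections in negative vectors. A regular element is conjugate into $\rO(3)\times\rO(19)$ and has one real eigenvalue in each factor. It lies in $C$ if and only if its eigenvector for $+1$ is positive. Let $\cR$ be the set of classes of regular $f\in\cH\cap C$ with $\Psi(f)\neq0$. For such $f$, let $v_+,v_-\in\Lambda$ be primitive eigenvectors for $+1$ and $-1$. Then $v_+^2>0>v_-^2$.

\begin{lemma}\label{lem:short}
There is an absolute $\delta_1>0$ such that all but $O(q^{20-\delta})$ classes in $\cR$ satisfy $|v_+^2|>q^{\delta_1}$ and $|v_-^2|>q^{\delta_1}$.
\end{lemma}

\begin{proof}
Let $R\geq2$, and let $\varepsilon>0$ be small. Let $Y\subset Y_H$ be the set of $g$ for which some $v\in\Lambda$ with $0<|v^2|\leq R$ satisfies $g^{-1}v\in B_{1+\varepsilon}(x_0\cup x_0^\perp)$. Such a vector has norm $O(R^{1/2})$ at $gx_0$. On a set $g_0B_2$ which meets $Y_R$, there are therefore $O(R^A)$ possible vectors $v$. Each of them imposes a condition of volume $O(\varepsilon)$, namely that the line through $g^{-1}v$ lie within $O(\varepsilon)$ of $x_0$ or $x_0^\perp$. Hence $\vol(Y)\ll R^{-c}+\varepsilon R^A$. Choose $\varepsilon$ to be a fixed negative power of $R$ for which $\vol(Y)\ll R^{-c}$.

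Suppose that $|v_+^2|\leq R$ or $|v_-^2|\leq R$, and write $x_f=g_fx_0$. We have $v_+\in x_f$ and $v_-\in x_f^\perp$. So every $g\in g_fB_{1+\varepsilon}$ lies in $Y$ and satisfies $g^{-1}fg\in\Omega:=B_{(1+\varepsilon)^2}$. Both $B_{1+\varepsilon}$ and $\Omega$ have volume of order $\varepsilon^{57}$. By Proposition \ref{prop:kernel} and \eqref{eq:cusp}, the number of such classes is
\[ \ll\varepsilon^{-57}\int_Yk_{1,\Omega}\ll q^{20}\bigl(R^{-c}+\varepsilon^{-57}q^{-c}(\log q)^3\bigr). \]
Take $R$ to be a small power of $q$.
\end{proof}

\begin{lemma}\label{lem:backtrack}
The number of non-ordinary classes in $\cR$ is $O(q^{20}p^{-1}(\log q)^3)$.
\end{lemma}

\begin{proof}
If $e=1$, a non-ordinary $f$ has integral trace. This is excluded by $\Psi(f)\neq0$.

Let $e\geq2$. For $g\in\rO(V)$, let $T(g)$ be the number of $p^{e-1}$-neighbors $M$ of $\Lambda$ with the following property: $g\Lambda$ is a $p$-neighbor of $M$, and the directions of $\Lambda$ and $g\Lambda$ from $M$ are orthogonal. Then $T=\sum c_{\lambda'}1_{\cH_{\lambda'}}$ with $c_{\lambda'}\geq0$ and $\lambda_1'\leq e$. Counting the pairs $(M,g\Lambda)$ gives
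\[ \sum c_{\lambda'}\deg_{\lambda'}\ll p^{20(e-1)}p^{19}=q^{20}/p. \]

Suppose that $f\in\cH$ is not ordinary. Let $\Lambda'$ be the $p$-neighbor of $\Lambda$ in the direction of $f\Lambda$. Then $M=f\Lambda$ is a $p^{e-1}$-neighbor of $\Lambda'$, and $f\Lambda'$ is a $p$-neighbor of $M$. The directions of $\Lambda'$ and $f\Lambda'$ from $M$ are those of $\Lambda$ and $f^2\Lambda$, so they are orthogonal. The triple $(\Lambda',f,M)$ determines $(\Lambda,f)\cong(M,f)$. After identifying $\Lambda'$ with $\Lambda$, we see that the number in question is at most the sum of $T(g)$ over the regular classes $[g]$. The first bound of Proposition \ref{prop:upper} finishes the proof.
\end{proof}

Call a class in $\cR$ \emph{generic} if it is ordinary and $|v_\pm^2|>q^{\delta_1}$. For the rest of this section we assume that $q$ is large.

For generic $f$, the lattice $\NS(\Lambda,F)$ is the saturation of $\bZ v_+\oplus\bZ v_-$. Since $v_-^2\neq-2$, the vector $v_+$ lies in a Weyl chamber, which is $f$-stable. Thus $f$ defines an object of $\cT$. Its characteristic polynomial is $(t^2-1)S$, with $S$ irreducible of degree $20$.

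Moreover, $\Gamma_f=\{\pm1\}$. Indeed, any other $\gamma\in\Gamma_f$ acts on $V_T\cong E$ by a root of unity and on $v_\pm$ by signs. So one of the lattices $\ker(\gamma\mp1)\subset\Lambda$ is nonzero and contained in $\NS(\Lambda,F)$. Its discriminant is bounded, because $\gamma$ has bounded order and $\Lambda$ is unimodular. Since $\bZ v_+\oplus\bZ v_-$ has index at most $2$ in $\NS(\Lambda,F)$, one of the numbers $|v_\pm^2|$ is bounded. This contradicts genericity.

\begin{proposition}\label{prop:generic}
Let $\cA$, $N$ and $\cU$ be as in Theorem \ref{th:distribution}. The number of generic classes with $S\in\cA$ and $f\bmod N\in\cU$ is
\[ 10\,\mu(\cA)\,\frac{\#\cU}{\#\cC_N}\,q^{20}+O_{\cA,N}(q^{20-\delta}). \]
\end{proposition}

\begin{proof}
Let $\Omega\subset B_4$ be the set of regular $b\in C$ with $\Psi(b)\neq0$, with characteristic polynomial in $(t^2-1)\cA$, and with fixed point in $B_2x_0$. This set is semialgebraic. We first show that
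\begin{equation}\label{eq:Weyl}
\vol(\Omega)=5\,\mu(\cA)\vol(B_2).
\end{equation}
Decompose $V_\bR$ orthogonally into a positive line, a negative line, one positive plane and nine negative planes. Let $\mathsf T=\SO(2)^{10}$ rotate the planes, and let $b_0$ be the reflection in the negative line. Every regular element of $C$ is conjugate into $b_0\mathsf T$. The conjugation map $G/\mathsf T\times b_0\mathsf T\to G$ has degree
\[ \bigl[\rO(1)^2\times\rO(2)\times(\rO(2)\wr\mathfrak S_9):\mathsf T\bigr]=2^{12}\,9! \]
over these elements. Its Jacobian at $b$ is the absolute value of the determinant of $1-b$ on $\bigwedge^2V_\bR/\mathrm{Lie}\,\mathsf T$. In terms of the rotation angles $\theta_i$, it equals
\[ 2\prod_{i<j}(2\cos\theta_i-2\cos\theta_j)^2\prod_i(2-2\cos\theta_i)(2+2\cos\theta_i). \]
This is twice the Weyl density of $\USp(20)$, whose mean over the torus is $2^{10}\,10!$. If $b$ is conjugate into $\Omega$, the set of $g$ with $g^{-1}bg\in\Omega$ is a translate of $B_2$. Since $2\cdot2^{10}\,10!/(2^{12}\,9!)=5$, we obtain \eqref{eq:Weyl}.

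Let $\tau$ be the indicator function of the set of $a\in\bK a_\lambda\bK$ such that $a\bmod N\in\cU$ and $\Tr(qa_p)\in\bZ_p^\times$. It is bi-invariant under $\bK(pN)$ and invariant under conjugation by $\Gamma$. Let $\bar\tau$ be the average of the functions $a\mapsto\tau(\gamma a)$, where $\gamma$ runs over $\Spin(\Lambda)(\bZ)$ modulo $pN$. The characters in $\mathfrak X$ are trivial on the spin group, so $M(\bar\tau,\Omega)=M(\tau,\Omega)$.

Every $f\in\cH\cap C$ has determinant $-1$. Its spinor norm is negative, has even valuation away from $p$, and has valuation $\equiv e\bmod2$ at $p$. So it equals $-q$ modulo squares. By strong approximation, $\gamma f\bmod N$ is uniformly distributed in $\cC_N$, and independently the direction of $\gamma f\Lambda$ is uniformly distributed among the $\nu$ isotropic lines. The lattice $(\gamma f)^{-1}\Lambda$ does not depend on $\gamma$. Hence $\bar\tau$ takes the constant value
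\[ u=\frac{\#\cU}{\#\cC_N}\cdot\frac{p^{20}}{\nu} \]
on $\cH\cap C$, and $k_{\bar\tau,\Omega}=u\,k_{1,\Omega}$. Applying Proposition \ref{prop:kernel} to $\tau$, $\bar\tau$ and $1$, we find
\[ k_{\tau,\Omega}(g)=u\deg_\lambda\vol(\Omega)+O_{\cA,N}\bigl(p^Aq^{20-c}\rho(g)\bigr). \]
By Lemma \ref{lem:mass}, the left side vanishes outside $Y_H$. We integrate over $Y_H$, unfold, and divide by $\vol(B_2)$. This gives
\begin{equation}\label{eq:weighted}
\sum_{[f]}\frac1{\#\Gamma_f}=5\,\mu(\cA)\,\frac{\#\cU}{\#\cC_N}\,q^{20}+O_{\cA,N}\bigl(p^Aq^{20-c}(\log q)^3\bigr),
\end{equation}
where the sum is over the ordinary classes in $\cR$ with $S\in\cA$ and $f\bmod N\in\cU$.

Put $\eta=c/2A$, with the constants of \eqref{eq:weighted}. If $p\leq q^\eta$, the error term is $O(q^{20-\delta})$. If $p>q^\eta$, we repeat the argument without the condition on $\Tr(qa_p)$. The level is then $N$, so the factor $p^A$ disappears. The main term is multiplied by $\nu/p^{20}=1+O(1/p)$, and the additional classes are bounded by Lemma \ref{lem:backtrack}. In both cases \eqref{eq:weighted} holds with error $O(q^{20-\delta})$. By Lemma \ref{lem:short} we may restrict the sum to generic classes, and these have $\#\Gamma_f=2$.
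\end{proof}

\begin{lemma}\label{lem:tenth}
Among the generic classes with a given characteristic polynomial and a given conjugacy class modulo $N$, exactly one tenth define positive triples.
\end{lemma}

\begin{proof}
The form on $V_T\cong E$ is $\Tr_{E/\bQ}(\beta x\bar y)$, where $\beta\in E_0^\times$ is positive at exactly one of the ten real places of $E_0$. The triple is positive if and only if this is the place determined by $\iota$ and the root of $S$ in $\bQ_p$ of valuation $e$. So it suffices to show that any two real places $v\neq v'$ occur equally often.

By class field theory there is $b\in E_0^\times$ which is negative exactly at $v$ and $v'$ and is a local norm from $E$ at every finite place. It is unique modulo global norms. Replacing $\beta$ by $b\beta$ gives a bijection between the rational isometry classes of pairs $(V,f)$ belonging to $v$ and those belonging to $v'$. Corresponding pairs have the same signature and the same automorphism group $\{x\in E\mid x\bar x=1\}\times\{\pm1\}^2$. They become isomorphic over the finite ad\`eles, compatibly with this group. Such an isomorphism gives a bijection between their even unimodular lattices, modulo automorphisms. It preserves $v_\pm^2$ and all local conditions on $f$.
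\end{proof}

\section{Non-ordinary K3 surfaces}\label{sec:nonordinary}

In this section we show that the non-ordinary surfaces contribute only to the error term. We use the Tate conjecture for K3 surfaces freely.

\subsection{Finite height}

Let $X/\bF_q$ have finite height $h$, so that $h\leq10$, and let $\xi_0$ be a primitive ample class on $X$. We need the following results, which hold for all $p$. Our group $I$ is the quotient by $\mathbb G_m$ of the group so denoted in \cite{IIK}.

\begin{theorem}[{\cite[\S\S6--10]{IIK}}]\label{th:IIK}
\leavevmode
\begin{enumerate}
\item Frobenius is semisimple on $H^2$, and the $\ell$-adic and crystalline Tate conjectures hold for $X\times X$.
\item There is a connected reductive $\bQ$-group $I$ acting on the $\ell$-adic and crystalline $H^2$ of $\overline X$, such that $I_{\bQ_\ell}$ is the centralizer in $\SO(\xi_0^\perp)$ of a sufficiently divisible power of Frobenius. The group $I(\bQ)$ acts by algebraic correspondences, and $I_{\bQ_p}$ acts on the formal Brauer group up to isogeny.
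\item Let $\mathbf T\subset I$ be a maximal torus. Let $\cG$ be a lift of the formal Brauer group to a finite extension of $W(\Fbar)$, to which the action of $\mathbf T$ extends up to isogeny. Then $(\overline X,\xi_0)$ has a lift $\cX$ such that $\mathbf T(\bQ)$ acts on $H^2(\cX_\bC,\bQ(1))$ by Hodge isometries and
\[ H^2(\cX_\bC,\bZ_p(1))=T_p\cG\oplus H^2_{\mathrm{cris}}(\overline X)^{\varphi=p}\oplus(T_p\cG)^\vee. \]
The action and the decomposition are compatible with the comparison isomorphisms.
\end{enumerate}
\end{theorem}

The decomposition in (3) comes from the construction of the lift in \cite[\S7]{IIK}. For $p\geq5$ see also \cite{BY}.

\begin{lemma}\label{lem:lift}
There is a lift $\cX$ of $\overline X$ with $\Pic(\cX_\bC)=\Pic(\overline X)$ for which Frobenius is induced by a Hodge isometry $f$ of $H^2(\cX_\bC,\bQ(1))$. After identifying $H^2(\cX_\bC,\bZ(1))$ with $\Lambda$, the element $f$ is of K3 type and lies in $\cH_\lambda$, where
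\[ \lambda_1,\dots,\lambda_h\in\{\lfloor e/h\rfloor,\lceil e/h\rceil\},\qquad \sum_i\lambda_i=e,\qquad \lambda_i=0\ \text{ for } i>h. \]
Each value occurs among $\lambda_1,\dots,\lambda_h$ with multiplicity divisible by $m$.
\end{lemma}

\begin{proof}
Let $f_T$ act as Frobenius on the transcendental part of $H^2(\overline X,\bQ_\ell(1))$ and as the identity on $\Pic(\overline X)$. It is a rational polynomial in Frobenius. By Theorem \ref{th:IIK}(1), numerical equivalence on $\overline X\times\overline X$ agrees with $\ell$-adic and crystalline homological equivalence. So the correspondences on $H^2$ form a $\bQ$-algebra $\mathcal E$ such that $\mathcal E\otimes\bQ_\ell$ acts faithfully. By (2), $I$ is a $\bQ$-subgroup of the unit group of $\mathcal E$. Since $f_T$ lies in $\mathcal E$ and in $I(\bQ_\ell)$, it lies in $I(\bQ)$. Choose a maximal torus $\mathbf T$ containing it.

The endomorphism ring of the formal Brauer group of $\overline X$ is the maximal order in a central division algebra of degree $h$ over $\bQ_p$. Choose a maximal subfield $J$ containing the image of $\mathbf T(\bQ_p)$. Let $\cG$ be the Lubin--Tate lift with an action of $\cO_J$, and take $\cX$ from (3).

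The fixed space of $f_T$ is a rational Hodge substructure with Hodge--Tate weight $0$. It therefore consists of divisor classes, and by dimension it equals $\Pic(\overline X)_\bQ$. The classes in $\Pic(\overline X)$ are integral at every prime, including $p$ by (3). Hence $\Pic(\cX_\bC)=\Pic(\overline X)$. Combining $f_T$ with the action of Frobenius on this lattice gives $f$.

The isometry $f$ is integral away from $p$ and preserves the middle summand in (3). It acts on $T_p\cG\cong\cO_J$ by an element $\pi^{\pm1}$, where $\pi\in J$ has valuation $e/h$. The elementary divisors of $\pi$ on $\cO_J$ have the stated exponents. Their multiplicities are divisible by $m:=[J:\bQ_p(\pi)]$, because $\cO_J$ is free of rank $m$ over the integers of $\bQ_p(\pi)$.

The eigenvalues of $f$ which are not $p$-adically integral are the conjugates of $\pi^{-1}$ over $\bQ_p$, each with multiplicity $m$. By Kronecker's theorem, the characteristic polynomial of $f$ therefore has a single non-cyclotomic irreducible factor, of multiplicity $m$. Since $f$ fixes an ample class, it is of K3 type.
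\end{proof}

Choose such a lift for every $X$ of finite height. When $m>1$, the class $[f]$ does not determine the Hodge structure, and it can arise from many surfaces.

\begin{lemma}\label{lem:fibres}
A given class $[f]$ arises from $O(q^{m-1}w(f))$ surfaces in $\KK(q)$.
\end{lemma}

\begin{proof}
Fix an $f$-stable Weyl chamber of $\Lambda\cap V_T^\perp$ and a primitive $f$-invariant vector $\xi$ in it, with $\xi^2=2d$. Suppose that $X$ gives rise to $[f]$. By the observation in \S\ref{sec:Taelman}, we can choose the identification with $(\Lambda,f)$ so that this chamber is the common ample cone of $\overline X$ and $\cX_\bC$. Then $\xi$ is a polarization of $\cX$, and its restriction to $X$ is defined over $\bF_q$. The period of $\cX_\bC$ is an $f$-stable positive plane in $V_T\otimes\bR$, with one of its two orientations. So $(\cX_\bC,\xi)$ lies in the image of $Z\to\cM_{2d}(\bC)$, where $Z$ is the union of $\Gamma_f'\backslash\bB_f$ and its complex conjugate. This image is algebraic, of dimension $m-1$.

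We next construct a quasi-finite morphism $\kappa\colon\cM_{2d}\to\bP^n_{\bZ_{(p)}}$. Zarhin's trick turns the Kuga--Satake scheme into a principally polarized abelian scheme of dimension $2^{24}$, whose moduli map is still quasi-finite. A fixed power of the Hodge bundle defines a quasi-finite map over $\bZ$ from the moduli space of such abelian schemes to some $\bP^n$, by \cite[Chapter V]{FC}. This gives $\kappa$ on a finite \'etale cover of $\cM_{2d}$.

To see that $\kappa$ descends, it is enough, by flatness, to check that its value at a complex point does not depend on the marking. Two markings differ by an isometry of $L$ acting trivially on $L^\vee/L$. Such isometries are products of reflections in vectors $u$ with $u^2=\pm2$, by Kneser's theorem \cite[\S1]{GHS}. Each such $u$ is a unit of $\Cl(\widetilde L)$. Left multiplication by $u$ intertwines the two complex structures and preserves the polarization form up to sign. So the polarized abelian varieties are isomorphic, and $\kappa$ descends.

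Let $M$ be the coarse space of the open substack of $\cM_{2d}$ where the class is ample. It is separated. By Zariski's main theorem, it is open in a scheme $M^*$ finite over $\bP^n$. Let $\overline Z\subset M^*_\bC$ be the closure of the part of the image of $Z$ which lies in $M$. The curvature of the Hodge metric on $\kappa^*\cO(1)$ is an absolute multiple of the invariant K\"ahler form. By \cite{Mum}, degrees can be computed by integrating this form. Hence $\deg\overline Z\ll w(f)$.

Take the closure of $\overline Z$ over the ring of integers of $\bC_p$, and let $Z_0$ be its special fibre. By flatness, $Z_0$ has pure dimension $m-1$ and the same degree. Each $(\overline X,\xi)$ is a point of $Z_0$ whose image under $\kappa$ is $\bF_q$-rational. It is thus a common zero of the sections $x_i^qx_j-x_ix_j^q$ of $\cO(q+1)$. These sections have finitely many common zeros on $Z_0$. Cutting by $m-1$ general linear combinations of them, we find at most $(q+1)^{m-1}\deg\overline Z$ such points.

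Finally, the number of $\bF_q$-forms of $(\overline X,\xi)$ is at most the order of its automorphism group. This finite group acts faithfully on $\ell$-adic cohomology \cite[Theorem 1.4]{Keum}. It therefore embeds in $\mathrm{GL}_{22}(\bF_3)$ or $\mathrm{GL}_{22}(\bF_5)$, and has bounded order.
\end{proof}

\begin{proposition}\label{prop:finite-height}
The number of $X\in\KK(q)$ of finite height $h\geq2$ is $O(q^{20-\delta})$.
\end{proposition}

\begin{proof}
We may fix $h$ and $m$. This determines $\lambda$, and $e/10\leq\lambda_1\leq e$. By Lemma \ref{lem:fibres}, we must bound $q^{m-1}\sum w(f)$.

If $m\geq2$, the $\lambda_i$ come in blocks of $m$ equal values. Hence
\[ \sum_i(22-2i)\lambda_i\leq\frac em\sum_{i=1}^m(22-2i)=(21-m)e, \]
and $q^{m-1}\deg_\lambda\ll q^{20}$ by \eqref{eq:degree}. Since $f$ has a repeated eigenvalue, $\Psi(f)=0$. The second bound of Proposition \ref{prop:upper} applies.

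If $m=1$ and $e=1$, the eigenvalues of $f$ have valuation at least $-1/h>-1$. So $\Tr f$ is an integer, and again $\Psi(f)=0$. The same bound applies.

If $m=1$ and $e\geq2$, then $\lambda_1\leq\lceil e/2\rceil\leq2e/3$. Hence $\deg_\lambda\ll p^{18e+2\lambda_1}\leq q^{20-2/3}$, and the first bound of Proposition \ref{prop:upper} suffices.
\end{proof}

\subsection{The supersingular case}

\begin{proposition}\label{prop:supersingular}
The number of supersingular $X\in\KK(q)$ is $O(q^{19}(\log q)^2)$.
\end{proposition}

\begin{proof}
The lattice $P=\Pic(\overline X)$ has signature $(1,21)$ and discriminant group $(\bZ/p)^{2\sigma}$, where $1\leq\sigma\leq10$. Frobenius acts on $P$ by an isometry $g$ of finite order which preserves the ample cone.

Suppose first that $p\leq23$. There are finitely many lattices $P$, and each $\rO(P)$ has finitely many conjugacy classes of elements of finite order. For each pair $(P,g)$, all $g$-stable chambers are equivalent. Hence $X$ has a polarization of bounded degree over $\bF_q$. The corresponding moduli stacks are of finite type and of dimension $19$, so there are $O(q^{19})$ such surfaces.

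Now let $p>23$. Then $p$ does not divide the order of $g$. Put $P_0=pP^\vee/pP$, a quadratic space of dimension $2\sigma$ over $\bF_p$, and let $\varphi$ be the $p$-power Frobenius of $P_0\otimes\Fbar$. The period of $\overline X$ is a strictly characteristic subspace $K\subset P_0\otimes\Fbar$. It is determined by the isotropic line
\[ l=K\cap\varphi K\cap\dots\cap\varphi^{\sigma-1}K, \]
and the lines $\varphi^il$ span $P_0\otimes\Fbar$; see \cite[\S3]{Ogus79}. By the Torelli theorem \cite{Ogus83}, an isometry of Picard lattices which respects periods and ample cones is induced by a unique isomorphism. The Weyl group and $-1$ preserve $K$. Therefore $(P,g,l)$ determines $X$ over $\bF_q$.

Replacing $g$ by its inverse if necessary, we have $\varphi^el=gl$. This has two consequences. First, $l$ is an $\bF_q$-point of a twisted form of a smooth quadric of dimension $2\sigma-2$. For given $(P,g)$ there are thus $O(q^{2\sigma-2})$ choices of $l$. Second, $P_0\otimes\Fbar$ is generated over $\Fbar[g]$ by the $e$ lines $l,\dots,\varphi^{e-1}l$. Let $r_\zeta$ and $s_\zeta$ be the multiplicities of $\zeta\in\Fbar$ as an eigenvalue of $g$ on $P/pP$ and on $P_0$. Then $s_\zeta\leq e$.

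It remains to count the pairs $(P,g)$. The sum of the lattices $P_n=\ker\Phi_n(g)$, $n\geq1$, has bounded index in $P$, prime to $p$. So it suffices to count the $P_n$. They are quadratic lattices for $n\leq2$ and hermitian lattices over $\bZ[t]/(\Phi_n)$ for $n\geq3$, and they are definite for $n\geq2$. Their discriminants are bounded away from $p$. At $p$ they have only a unimodular and a $p$-modular Jordan component, whose ranks are given by the numbers $r_\zeta-s_\zeta$ and $s_\zeta$. In particular, they lie in boundedly many genera.

By the mass formula \cite{CS,GY}, a definite genus of this kind has $O(p^{b_n}\log p)$ classes, where
\[ b_n=\frac12\sum_{\zeta\text{ of order }n}s_\zeta(r_\zeta-s_\zeta). \]
The logarithm is needed only for binary quadratic lattices. The same bound holds for $P_1$: use the class number formula if its rank is $2$, and the bounded number of spinor genera if its rank is at least $3$. We have
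\[ \sum_nb_n\leq\frac e2\sum_\zeta(r_\zeta-s_\zeta)=e(11-\sigma). \]
The number of surfaces with a given $\sigma$ is therefore
\[ \ll q^{11-\sigma}q^{2\sigma-2}(\log p)^2\leq q^{19}(\log q)^2. \qedhere \]
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorems \ref{th:count}, \ref{th:typical} and \ref{th:distribution}]
By Propositions \ref{prop:finite-height} and \ref{prop:supersingular}, there are $O(q^{20-\delta})$ non-ordinary surfaces. An ordinary surface is determined by the class of $f=q^{-1}F$. This is an ordinary element of $\cH$, of K3 type with $m=1$. By Proposition \ref{prop:upper} there are finitely many such classes, so we may assume that $q$ is large.

By the same proposition, $O(q^{20-\delta})$ of these classes have $\Psi(f)=0$. The others are regular and fix a positive vector, so they lie in $\cR$. By Lemma \ref{lem:short}, all but $O(q^{20-\delta})$ of them are generic.

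If $[f]$ is generic, then $P_X=(t^2-1)S$ with $S$ irreducible, $\Pic(\overline X)$ has rank $2$, and $\Pic(X)=\bZ v_+$ with $v_+^2>q^{\delta_1}$. Moreover, $\Aut(X)$ is the stabilizer of $\cK$ in $\Gamma_f=\{\pm1\}$, which is trivial. This proves Theorem \ref{th:typical}.

By Theorem \ref{th:Taelman}, a generic class comes from a K3 surface if and only if its triple is positive, and the surface is then unique. Theorem \ref{th:distribution} now follows from Proposition \ref{prop:generic} and Lemma \ref{lem:tenth}. Theorem \ref{th:count} is the case where $N=1$ and $\cA$ consists of all polynomials.
\end{proof}

The orbit count in the last proof is the one used for Selmer groups in \cite{Land}.

\begin{proof}[Proof of Corollary \ref{cor:statistics}]
If $P_X=(t^2-1)S$, then $(\#X(\bF_q)-q^2-1)/q$ is the sum of the roots of $S$. So (1) follows from Theorems \ref{th:count} and \ref{th:distribution}.

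For (2), the Hochschild--Serre spectral sequence identifies $H^2(X,\mu_N)$ with the Frobenius invariants of $H^2(\overline X,\mu_N)$. In particular $\#\Br(X)[N]\leq N^{22}$, so we may ignore the exceptions in Theorem \ref{th:typical}. If $\Pic(X)\cong\bZ$, the Kummer sequence shows that $N\cdot\#\Br(X)[N]$ is the number of fixed points of Frobenius on $\Lambda/N\Lambda$.

The set $\cC_N$ is a coset of the image of the spin group. By Burnside's lemma, the average number of fixed points on this coset is the number of orbits of the spin group which the coset preserves. An element of order $n$ in $\Lambda/N\Lambda$ corresponds to a primitive vector $v\in\Lambda/n\Lambda$. By Eichler's criterion its orbit is determined by $v^2/2\bmod n$, which takes all $n$ values. There are thus $\sum_{n\mid N}n$ orbits, and each is preserved by every isometry. By Theorem \ref{th:distribution}, the average order of $\Br(X)[N]$ tends to $N^{-1}\sum_{n\mid N}n=\sum_{n\mid N}1/n$.
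\end{proof}

\end{document}
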